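\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{pr}[thm]{Proposition}
\newtheorem{co}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{exm}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\fM}{\mathfrak{M}}

\title{Decomposition of length functions on Lie groups at all scales}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Length function, asymptotic decomposition, amenable Lie group, Yamabe's theorem, approximate group, volume doubling}
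\subjclass[2020]{22E15, 20F65, Secondary 53C30, 58J50}

\begin{document}

\begin{abstract}
We prove that a path in a connected amenable Lie group is, up to a bounded power, a product of boundedly many segments of one-parameter subgroups. The bounds depend only on the dimension. This gives an asymptotic decomposition of every proper symmetric length function with connected balls on a connected complex or linear Lie group, and a classification of such functions in the nilpotent case. We also show that all left-invariant geodesic distances on Lie groups of polynomial growth and given dimension have a common doubling constant. For compact groups this proves the conjecture of Eldredge, Gordina and Saloff-Coste.
\end{abstract}

\maketitle
\markright{Length functions at all scales}

A length function on a Lie group is a locally bounded function $\ell\ge0$ such that $\ell(gh)\le\ell(g)+\ell(h)$. To decompose it is to describe its balls, up to a bounded change of radius, as boxes in suitable coordinates. Guivarc'h did this for word length functions on nilpotent groups \cite{Gu}. Aristov did it for word length functions on connected linear complex Lie groups \cite{Ar19}, and then for the maximal length functions exponentially distorted on certain normal subgroups \cite{Ar22}. For arbitrary length functions only qualitative statements seem to be known, such as Cornulier's theorem that on a simple Lie group they are bounded or proper \cite{Co}.

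These decompositions concern particular functions and large balls, and their constants depend on the function. Here we show that there is a general theorem behind them. For a vector $X$ in the Lie algebra put
$$
I(X):=\{\exp tX:\ |t|\le1\}.
$$
Our main result, Theorem~\ref{main}, says that if $S$ is a symmetric set swept out by a path through the identity of a connected amenable Lie group, then
$$
S\subset I(X_1)\cdots I(X_C)\subset S^C
$$
for some $X_1,\dots,X_C$, where $C$ \emph{depends only on the dimension of the group}. The set $S$ may be large in some directions and small in others, and the path need only be continuous. If the eigenvalues of the adjoint action are bounded on $S$, then $S^C$ is moreover an approximate group.

The theorem has two kinds of consequences. At large scales it decomposes every proper symmetric length function with connected balls on a connected complex or linear Lie group (Theorem~\ref{lengths}). The functions in \cite{Ar19,Ar22} belong to this class. On nilpotent groups we get a complete classification by families of ellipsoids (Corollary~\ref{nilp}).

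The uniformity in the function and in the radius gives more. Eldredge, Gordina and Saloff-Coste \cite{EGS} conjectured that the left-invariant Riemannian metrics on a compact connected Lie group have a common volume doubling constant. The difficulty is that they have no common scale-invariant lower bound on Ricci curvature. As far as we know, the conjecture has been proved only for tori, for $\mathrm{SU}(2)$ \cite{EGS} and for quotients of $\mathrm{SU}(2)\times\R^n$ \cite{EGS2}. We prove it for all Lie groups of polynomial growth and all left-invariant geodesic distances, with a constant depending only on the dimension (Theorem~\ref{doubling}). It follows that $\lambda_1\diam^2$ is bounded in terms of the dimension on all compact homogeneous Riemannian manifolds (Corollary~\ref{homog}). Partial results on this bound are in \cite{EGS,JL,La}.

Theorem~\ref{main} can be viewed as a quantitative form of Yamabe's theorem that a path-connected subgroup of a Lie group is a Lie subgroup \cite{Ya}. The local part of our argument is Goto's proof of that theorem \cite{Go}, carried out in a norm built from iterated brackets, as in the work of Nagel, Stein and Wainger \cite{NSW}. The global part is an induction based on a version of the Frattini argument. Uniformity comes from ultraproducts, as in the theory of approximate groups \cite{BGT,Tao}, so the constants are not effective.

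The paper has two sections. In \S\,\ref{s:loc} we treat paths along which the eigenvalues of the adjoint action stay close to $1$. The main theorem is stated and proved in \S\,\ref{s:dec}, where its consequences are also derived.

\section{Lie algebras generated by paths}\label{s:loc}

We fix a positive integer $d$. All Lie groups are connected, real and of dimension at most $d$; a complex group is regarded as a real one. A \emph{path} is a continuous map on $[0,1]$ that starts at the identity of a group or at the zero of a Lie algebra. A path and its image are denoted by the same letter. A \emph{Peano set} is the image of a path. A connected finite union of continuous images of compact connected manifolds (possibly with boundary) is a Peano set, provided that it contains the identity.

\subsection*{Amenable groups}

A connected Lie group $G$ is \emph{amenable} when its Levi subgroups are compact. Connected Lie subgroups inherit this property.

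Let $G$ be amenable with Lie algebra $\fg$. Fix a composition series of the $G$-module $\fg\otimes\mathbb{C}$, with quotients $W_j$. On each $W_j$ the solvable radical acts by scalars and a Levi subgroup preserves a Hermitian form. If an operator $B$ preserves the series, we denote by $\Delta(B)$ the induced operator on the orthogonal sum $\bigoplus W_j$. We write $\Delta(g)$ for $\Delta(\Ad g)$ and $\Delta(X)$ for $\Delta(\ad X)$. Then
\begin{equation}\label{Delta}
\Delta(g)=\bigoplus_j\chi_j(g)\,\kappa_j(g),
\end{equation}
where the $\chi_j$ are positive characters and $\kappa:=\bigoplus\kappa_j$ is a unitary representation. In particular, $\Delta(g)$ is a normal operator with the same eigenvalues as $\Ad g$. Also, $\Delta=\kappa$ on commutators, and conjugation by $\Delta(g)$ preserves the norms of block diagonal operators.

\begin{lm}\label{flag}
Let $\Omega$ be a compact set of operators on $\fg$ preserving the composition series, and let $\eta>0$. Then there is a Euclidean norm on $\fg$ such that $\|B\|\le\|\Delta(B)\|+\eta$ for all $B\in\Omega$.
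\end{lm}
\begin{proof}
Identify $\fg\otimes\mathbb{C}$ with $\bigoplus W_j$ by splitting the series. The operators become block triangular. Rescale the summands to make the off-diagonal parts small, and restrict the resulting norm to $\fg$.
\end{proof}

\begin{lm}\label{logpath}
Let $\gamma$ be a path in $G$ with $\|\Delta(\gamma(t))-1\|\le1/8$ for all $t$. Then there is a path $\sigma$ in $\fg$ such that $\exp\sigma=\gamma$ and $\Delta(\sigma)=\log\Delta(\gamma)$.
\end{lm}
\begin{proof}
By Lemma~\ref{flag} we can assume that $\|\Ad\gamma(t)-1\|\le1/4$. Put $L(t):=\log\Ad\gamma(t)$. Consider the set of $t_0$ such that $L(t)\in\ad\fg$ for all $t\le t_0$. It is closed and contains $0$.

For such $t_0$ choose a continuous $\sigma_1$ on $[0,t_0]$ with $\ad\sigma_1=L$ and $\sigma_1(0)=0$. The path $\exp(-\sigma_1)\gamma$ lies in the centre of $G$, so it equals $\exp z$ for a path $z$ in the centre of $\fg$. Then $\sigma:=\sigma_1+z$ has the required properties on $[0,t_0]$.

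Since $\|\ad\sigma(t_0)\|<1/2$, the exponential map is a local diffeomorphism at $\sigma(t_0)$. Thus, for $t$ near $t_0$, we have $\gamma(t)=\exp X$ with $\|\ad X\|<1/2$, and hence $L(t)=\ad X$. So our set is also open.
\end{proof}

\subsection*{Adapted norms}

A compact subset $\Sigma$ of a finite-dimensional vector space contains a basis $Y_1,\dots,Y_m$ of its span such that each point of $\Sigma$ has coordinates in $[-1,1]$. Indeed, it suffices to maximize the volume of the parallelepiped. We call it a \emph{maximal basis} of $\Sigma$.

\begin{lm}\label{words}
There is $k=k(d)$ with the following property. For any $d^2$ real matrices of size at most $d$, each product of $k$ of them is a linear combination of products of fewer than $k$ of them (the empty product included). The coefficients are fixed polynomials in the entries.
\end{lm}
\begin{proof}
Take generic matrices over the polynomial ring in their entries. This ring is Noetherian, so the module generated by all the products is generated by finitely many of them.
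\end{proof}

A Euclidean norm on a Lie algebra is called \emph{admissible} if $\|[X,Y]\|\le\|X\|\,\|Y\|$. For such a norm the Campbell--Hausdorff product $X*Y$ and its derivatives satisfy universal bounds near $0$. So there are $0<r_1<r_0$, depending only on $d$, with the following properties. Products of at most $d+4$ vectors of length at most $2r_0$ are defined. Furthermore, if $E_1,\dots,E_m$ are orthonormal, then the map
\begin{equation}\label{Phi}
\Phi(t,z):=t_1E_1*\cdots*t_mE_m*z\qquad(z\perp E_1,\dots,E_m)
\end{equation}
has a smooth inverse on the ball of radius $r_1$, with values in $\{|t_i|\le r_0,\ \|z\|\le r_0\}$.

\begin{lm}\label{norm}
Let $\Sigma\subset\fg$ be compact with a maximal basis $(Y_i)$. Suppose that $\|\ad Y\|\le\varepsilon$ on $\Sigma$ for some Euclidean norm on $\fg$. Let $Q$ be the absolutely convex hull of the brackets
$$
[Y'_{i_1},[Y'_{i_2},\dots,Y'_{i_j}]\dots],\qquad\text{where }Y_i':=Y_i/\varepsilon\text{ and }1\le j\le k.
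$$
Then the subalgebra generated by $\Sigma$ has an admissible norm whose unit ball $B$ satisfies $B\subset Q\subset C_1B$, where $C_1$ depends only on $d$. In particular, $\|Y\|\le dC_1\varepsilon$ on $\Sigma$.
\end{lm}
\begin{proof}
In an orthonormal basis the entries of $\ad Y_i'$ are at most $1$ in absolute value. So Lemma~\ref{words} gives $[Y_i',Q]\subset C'Q$. Hence $Q$ spans the subalgebra generated by $\Sigma$. If $Z$ is one of the brackets above, then $\ad Z$ is an iterated commutator of at most $k$ operators $\ad Y_i'$. Therefore $[Q,Q]\subset C''Q$. Here $C'$ and $C''$ depend only on $d$. We can take for $B$ a suitable multiple of the John ellipsoid of $Q$.
\end{proof}

\subsection*{Ultraproducts}

We use the usual language of ultraproducts over a non-principal ultrafilter on $\mathbb{N}$; see \cite{Gol}. An \emph{internal} object is an ultraproduct of a sequence of ordinary ones. Ordinary theorems, including the lemmas above, apply to internal objects by {\L}o\'s's theorem. We denote by $\cO$ the ring of finite hyperreal numbers and by $\st$ the standard part, and we write $x\approx y$ when $x-y$ is infinitesimal. By \emph{saturation}, an internal set covered by an increasing sequence of internal sets lies in one of them.

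In the rest of this section $G$ is an internal amenable Lie group, $S$ is an internal compact symmetric subset containing $1$, and
$$
\Gamma:=\bigcup_{n\in\mathbb{N}}S^n.
$$
Paths, compact sets and norms are understood to be internal, and so is the interval in the definition of $I(X)$. The group $\Gamma$ is in general not internal. By saturation each of its internal subsets lies in some $S^n$. We call $X\in\fg$ a \emph{segment} of $\Gamma$ if $I(X)\subset\Gamma$. Finite multiples of segments are segments.

Let $\Sigma\subset\fg$ be compact, and suppose that $\|\Delta(Y)\|\le\varepsilon/2$ on $\Sigma$ for a standard $\varepsilon>0$. Denote by $\fM(\Sigma)$ the Lie algebra over $\cO$ generated by $\Sigma$. Lemmas~\ref{flag} and~\ref{norm} give an admissible norm on its span, which we call an \emph{$\varepsilon$-norm}. The vectors of finite length for this norm are exactly the elements of $\fM(\Sigma)$. In an orthonormal basis the structure constants are finite. Their standard parts define an ordinary real Lie algebra $\overline{\fM}(\Sigma)$, and this algebra is generated by $\st\Sigma$.

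\subsection*{A uniform version of Yamabe's theorem}

\begin{pr}\label{yam}
There is a standard $\varepsilon_0>0$ such that the following holds. If $\sigma$ is a path in $\fg$ with $\|\Delta(\sigma(t))\|\le\varepsilon_0$ for all $t$ and $\exp\sigma\subset\Gamma$, then $\exp\fM(\sigma)\subset\Gamma$.
\end{pr}
\begin{proof}
Choose $\varepsilon_0$ so that $\sigma$ lies in the ball of radius $r_1/2$ for a $2\varepsilon_0$-norm. Using an orthonormal basis, identify $\fM:=\fM(\sigma)$ with $\cO^n$ and $\overline{\fM}$ with $\R^n$. The Campbell--Hausdorff products of the two algebras differ infinitesimally.

Call a path $q$ in $\fM$ \emph{good} if $\exp q\subset\Gamma$. Let $\fw$ be the set of $X\in\R^n$ for which there are good paths $q_j$ and standard integers $n_j\to\infty$ (where $j\in\mathbb{N}$) such that
\begin{equation}\label{tang}
\st\max_t\|q_j(t)\|\to0\qquad\text{and}\qquad n_j\st q_j(1)\to X.
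\end{equation}
Changing $n_j$ and the sign of $q_j$, we see that $\fw$ is closed under multiplication by scalars.

Let $X\in\fw$ with $\|X\|\le r_0$, and let $\delta>0$ be standard. Then there is a good path $p$ such that
\begin{equation}\label{trace}
\|p(t)-tX\|\le\delta\qquad\text{for all }t.
\end{equation}
Indeed, take $j$ large and put $p((i+s)/n_j):=(i\,q_j(1))*q_j(s)$ for $0\le i<n_j$ and $s\in[0,1]$.

Apply \eqref{trace} to a small multiple of $X$ with $\delta=j^{-2}$, and take initial pieces of the resulting paths. This shows that we can always assume $n_j=j$ in \eqref{tang}. Now let $q_j$ and $q_j'$ correspond to $X$ and $X'$. The paths $q_j*q_j'$ show that $X+X'\in\fw$. The paths $q_j*q_j'*(-q_j)*(-q_j')$, with $n_j=j^2$, show that $[X,X']\in\fw$. So $\fw$ is a subalgebra of $\overline{\fM}$.

Let $E_1,\dots,E_m$ be an orthonormal basis of $\fw$, and let $\Phi$ be the map \eqref{Phi} for $\overline{\fM}$. Approximate each $t\mapsto tE_i$ as in \eqref{trace} and multiply the approximations. For every standard $\delta>0$ this gives an internal continuous map $P_\delta$ on the cube $\{|t_i|\le r_0\}$ such that
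$$
P_\delta(0)=0,\qquad\exp P_\delta(t)\in\Gamma,\qquad\|P_\delta(t)-\Phi(t,0)\|\le\delta.
$$

Write $\sigma(s)=\Phi(t(s),z(s))$. We claim that $z(s)\approx0$ for all $s$. Otherwise, for each large standard $j$ there is a first $s_j$ with $\|z(s_j)\|=1/j$. Consider the good path
$$
q_j(s):=\bigl(-P_{j^{-2}}(t(s))\bigr)*\sigma(s)\qquad(0\le s\le s_j).
$$
It differs from $z(s)$ by $O(j^{-2})$. So a subsequence of $j\st q_j(s_j)$ converges to a unit vector that is orthogonal to $\fw$. By \eqref{tang} this vector belongs to $\fw$, a contradiction.

Thus $\st\sigma\subset\fw$. Since $\st\sigma$ generates $\overline{\fM}$, we get $\fw=\overline{\fM}$. So $t\mapsto\Phi(t,0)$ is a diffeomorphism between neighbourhoods of $0$ in $\R^n$. For small $\delta$, Brouwer's theorem shows that the range of $P_\delta$ contains a ball about $0$ of standard positive radius. Every element of $\fM$ is a standard integer multiple of a point of this ball, and hence its exponential is in $\Gamma$.
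\end{proof}

Denote by $\fL$ the set of segments $X$ of $\Gamma$ such that $\Delta(X)\approx0$.

\begin{df}
An internal subset $Q$ of a subgroup $\Lambda\subset G$ is \emph{generic} in $\Lambda$ if every internal subset of $\Lambda$ is covered by finitely many translates $gQ$ with $g\in\Lambda$.
\end{df}

\begin{lm}\label{Llemma}
\emph{(A)} The set $\fL$ is a Lie algebra over $\cO$ and is invariant under $\Ad\Gamma$. It contains every path $\sigma$ such that $\Delta(\sigma)\approx0$ and $\exp\sigma\subset\Gamma$. Every path in $\Gamma$ along which $\Delta\approx1$ is the exponential of a path in $\fL$.

\emph{(B)} Let $\Sigma\subset\fL$ be compact and $\fM:=\fM(\Sigma)$. Then $\exp\fM$ is a subgroup of $\Gamma$ and has a generic subset. Each internal subset of $\exp\fM$ lies in $I(X_1)\cdots I(X_n)$ for some linearly independent $X_i\in\fM$.
\end{lm}
\begin{proof}
(A) If $\Delta(\sigma)\approx0$ and $\exp\sigma\subset\Gamma$, then $\fM(\sigma)\subset\fL$ by Proposition~\ref{yam}. For $X,Y\in\fL$, apply this to the broken line through $0,X,0,Y$. We see that $\fL$ is a Lie algebra over $\cO$. Invariance follows from \eqref{Delta}, and the last assertion follows from Lemma~\ref{logpath}.

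(B) By (A), we have $\fM\subset\fL$. Let $B$ be the unit ball of an $\varepsilon$-norm for $\Sigma$, so that $\fM=\bigcup_i iB$. By saturation it suffices to consider the sets $\exp(iB)$.

The compact set $iB$ generates $\fM$, and $\Delta\approx0$ on it. So it has $\varepsilon$-norms for all standard $\varepsilon>0$. Choose one for which $iB$ lies in the ball of radius $r_1$. Then $iB*iB\subset\fM$, which shows that $\exp\fM$ is a group. The chart \eqref{Phi} for an orthonormal basis gives the vectors $X_1,\dots,X_n$.

The two norms have the same vectors of finite length, so $B$ contains a ball of standard positive radius for the new norm. If $\{x_1,\dots,x_p\}$ is a sufficiently fine finite net in the ball of radius $r_1$, then $iB\subset\bigcup_j x_j*B$. Hence $\exp B$ is generic.
\end{proof}

\section{The uniform decomposition theorem}\label{s:dec}

Our main result is as follows.

\begin{thm}\label{main}
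For every $d$ there are integers $C$ and $D$ with the following properties. Let $G$ be a connected amenable Lie group of dimension at most $d$, and let $S\subset G$ be a symmetric Peano set.

\emph{(A)} There are $X_1,\dots,X_C\in\fg$ such that
$$
S\subset I(X_1)\cdots I(X_C)\subset S^C.
$$

\emph{(B)} If $G$ is solvable, then there are linearly independent $X_1,\dots,X_m\in\fg$ such that $S\subset I(X_1)\cdots I(X_m)\subset S^C$. If $G$ is nilpotent, then there is an ellipsoid $E$ centred at $0$ in a subalgebra of $\fg$ such that $[E,E]\subset E$ and $S\subset\exp E\subset S^C$.

\emph{(C)} If all eigenvalues of $\Ad s$, for $s\in S$, are at most $2$ in absolute value, then $S^{2C}$ is covered by $D$ left translates of $S^C$.
\end{thm}

We need the stability of semisimple subalgebras \cite{PR}; see also \cite{CSS}. It says the following. Let $\varphi$ be an embedding of a semisimple Lie algebra $\fs$ into a finite-dimensional real Lie algebra $(V,\mu)$. Then for Lie brackets $\mu'$ on $V$ tending to $\mu$ there are homomorphisms $\fs\to(V,\mu')$ tending to $\varphi$.

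The theorem will be deduced from its internal version.

\begin{pr}\label{internal}
Let $\gamma$ be a path in an internal amenable Lie group $G$. Put $S:=\gamma\cup\gamma^{-1}$ and $\Gamma:=\bigcup S^n$.

\emph{(A)} There are finitely many segments $X_1,\dots,X_m$ of $\Gamma$ such that $\gamma\subset I(X_1)\cdots I(X_m)$.

\emph{(B)} If the eigenvalues of $\Ad g$ are finite for all $g\in\Gamma$, then $\Gamma$ has a generic subset.
\end{pr}
\begin{proof}
Let $H$ be the closure of $\st\kappa(\Gamma)$ in the standard unitary group. The set $\st\kappa(\gamma)$ is connected and contains $1$, so $H$ is a compact connected Lie group. Denote its Lie algebra by $\fh$. We argue by induction on the pair $(\dim G,\dim H)$, ordered lexicographically.

\medskip
\emph{Case 1: $\Delta(\gamma(t))\approx1$ for all $t$.} By Lemma~\ref{Llemma}, we have $\gamma=\exp\sigma$ for a path $\sigma$ in $\fL$, and $\Gamma=\exp\fM(\sigma)$. Both assertions follow from the same lemma.

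In the other two cases we split a factor off $\gamma$ so that the inductive hypothesis applies to what is left.

\medskip
\emph{Case 2: $H$ is not abelian.} We first construct a compact semisimple subgroup of $\Gamma$.

There is $g\in\Gamma$ such that $\st\kappa$ is not identically $1$ on the path $p(t):=\gamma(t)g\gamma(t)^{-1}g^{-1}$. On this path $\Delta=\kappa$, and $\st\kappa$ takes values in the closed subgroup $[H,H]$. Choose a small standard $\varepsilon>0$, and stop $p$ at the first time $t_1$ when $\|\kappa(p(t_1))-1\|=\varepsilon$. Then $Y:=\log\st\kappa(p(t_1))$ is a non-zero element of $[\fh,\fh]$. The ideal $\fs$ of $\fh$ generated by $Y$ is semisimple. It is spanned by the conjugates of $Y$ under finitely many elements $\st\kappa(g_i)$ with $g_i\in\Gamma$.

Let $q$ be the path that runs back and forth along each of the paths $g_ipg_i^{-1}$. Then $\|\Delta(q)-1\|\le\varepsilon$. By Lemma~\ref{logpath} we have $q=\exp\sigma$ with $\|\Delta(\sigma)\|\le2\varepsilon\le\varepsilon_0$. Put $\fM:=\fM(\sigma)$. Proposition~\ref{yam} gives $\exp\fM\subset\Gamma$.

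The operators in $\Delta(\fM)$ are finite and skew-Hermitian. So $\st\Delta$ induces a homomorphism on $\overline{\fM}$, and its range contains $\fs$. By Levi's theorem this homomorphism has a section over $\fs$. By stability, the section is the standard part of an internal homomorphism $\psi\colon{}^*\fs\to\fg$ with $\psi(\fs)\subset\fM$.

Let $K$ be the compact simply connected group with Lie algebra $\fs$. Integrate $\psi$ to a homomorphism $\psi\colon{}^*K\to G$ and put $\mathcal{K}:=\psi({}^*K)$. The group $K$ is a product of finitely many sets $I(E)$ with $E\in\fs$. Hence $\mathcal{K}$ is a product of finitely many sets $I(X)$, where the $X$ are segments of $\Gamma$. Moreover, $\st\kappa\psi$ is the natural covering $K\to\exp\fs$.

Let $H'$ be the identity component of the centralizer of $\exp\fs$ in $H$. Then $K\times H'\to H$ is a finite covering. The path $\kappa(\gamma)$ is infinitesimally close to ${}^*H$. Project it to ${}^*H$ by the nearest point map, and lift the projection to a path $(h(t),h'(t))$ in ${}^*(K\times H')$. Define $\gamma'$ by
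\begin{equation}\label{split2}
\gamma(t)=\psi(h(t))\,\gamma'(t).
\end{equation}
Then $\gamma'$ is a path in $\Gamma$ and $\st\kappa(\gamma')\subset H'$. Since $\dim H'<\dim H$, the inductive hypothesis applies to $\gamma'$. Now (A) follows from \eqref{split2}.

\medskip
\emph{Case 3: $H$ is abelian and Case 1 does not hold.} We move $\gamma$ into a proper subgroup of $G$.

Choose a small standard $\varepsilon>0$, and let $a$ be the first point of $\gamma$ such that $\|\Delta(a)-1\|=\varepsilon$. By Lemma~\ref{logpath} we can write $a=\exp A$. Put $T:=\Ad a$. The eigenvalues of $T$ are finite. Since $\Delta(a)$ is normal, not all of them are infinitesimally close to $1$.

Write $\fg=\fg_0\oplus\fg_+$, where $\fg_0$ is the spectral subspace of $T$ for the eigenvalues $\approx1$, and $\fg_+\ne0$ is the spectral subspace for the others. Since $T$ is an automorphism, $\fg_0$ is a subalgebra. It contains $A$. It is not an ideal, for otherwise $T$ would act trivially on $\fg/\fg_0$.

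The characteristic polynomial of $T$ factors accordingly as $f_0f_+$. Both factors have finite coefficients, and neither their resultant nor $f_+(1)$ is infinitesimal. Therefore the projections $P_0$ and $P_+$ onto $\fg_0$ and $\fg_+$, as well as $(1-T)^{-1}P_+$, are polynomials in $T$ with coefficients in $\cO$.

As $H$ is abelian, \eqref{Delta} shows that $\Delta\approx1$ on the path $\gamma(t)a\gamma(t)^{-1}a^{-1}$. By Lemma~\ref{Llemma}, there is a path $W$ in $\fL$ such that
$$
\gamma(t)\,a\,\gamma(t)^{-1}=\exp(W(t))\,a.
$$
Put $\Sigma:=\bigcup_{i<d}T^iW$. This is a compact subset of $\fL$. Its $\cO$-span is $T$-invariant by the Cayley--Hamilton theorem.

Consider the $\delta$-norms for $\Sigma$, where $\delta>0$ is standard. The operator $T$ acts on a maximal basis of $\Sigma$ by a finite matrix. So it sends each bracket in Lemma~\ref{norm} to a combination of brackets of the same length, with coefficients that do not depend on $\delta$. Hence the norms of $T$, $P_0$, $P_+$ and $(1-T)^{-1}P_+$ on the span of $\fM(\Sigma)$ have a finite bound that is \emph{independent of $\delta$}.

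On this span consider the map
$$
F(X+Z):=X*Z*(-TX)\qquad(X\in\fg_+,\ Z\in\fg_0).
$$
Its derivative at $0$ is $(1-T)P_++P_0$. By the inverse function theorem, $F$ has a continuous inverse with finite values on a ball of standard radius $\rho>0$, where $\rho$ does not depend on $\delta$. For small $\delta$ the path $W$ lies in this ball. So there are paths $X(t)$ in $\fg_+\cap\fM(\Sigma)$ and $Z(t)$ in $\fg_0\cap\fM(\Sigma)$ such that $W=X*Z*(-TX)$. This means that
$$
\gamma\,a\,\gamma^{-1}=\exp(X)\exp(Z)\,a\exp(-X).
$$
Define $\gamma'$ by
\begin{equation}\label{split3}
\gamma(t)=\exp(X(t))\,\gamma'(t).
\end{equation}
Then $\gamma'$ is a path in $\Gamma$, and $\gamma'a\gamma'^{-1}=\exp(Z)\,a$.

Fix $t$. The operator $\Ad(\exp Z)\,T$ preserves $\fg_0$. By Lemma~\ref{flag}, there is a norm in which $T$ is finite and $\Ad(\exp Z)\approx1$. Hence all eigenvalues of this operator on $\fg_0$ are $\approx1$. On the other hand, it equals $\Ad(\gamma')\,T\Ad(\gamma')^{-1}$, whose spectral subspace for the eigenvalues $\approx1$ is $\Ad(\gamma')\fg_0$. Comparing dimensions, we get $\Ad(\gamma')\fg_0=\fg_0$.

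Thus $\gamma'$ lies in the identity component $G'$ of the normalizer of $\fg_0$. This group is amenable, and $\dim G'<\dim G$ because $\fg_0$ is not an ideal. So the inductive hypothesis applies to $\gamma'$ in $G'$. Now (A) follows from \eqref{split3} and Lemma~\ref{Llemma}(B).

\medskip
\emph{Proof of} (B) \emph{in Cases 2 and 3.} Let $\Gamma'$ be the group generated by $\gamma'$. It inherits the hypothesis on eigenvalues, so by induction it has a generic subset $Q'$.

We define a path $\tau$ in $\fL$. In Case 3 put $\tau:=X$ and $\mathcal{K}:=\{1\}$. In Case 2, the commutators of elements of $\mathcal{K}$ with points of $\gamma'$ form a Peano set in $\Gamma$. We have $\Delta\approx1$ on this set, because $H'$ centralizes $\exp\fs$. By Lemma~\ref{Llemma}(A), it equals $\exp\tau$ for a path $\tau$ in $\fL$.

By the hypothesis and Lemma~\ref{flag}, the operators in $\Ad S$ have finite entries in some basis. Apply Lemma~\ref{words} to a maximal basis of $\Ad S$. It shows that the $\cO$-span of $\Ad\Gamma$ equals that of $\Ad S^k$. Therefore $\fM(\Ad(S^k)\tau)$ is invariant under $\Ad\Gamma$. By Lemma~\ref{Llemma}(B), its exponential $\mathcal{N}$ is a normal subgroup of $\Gamma$ and has a generic subset $Q$.

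By \eqref{split2} or \eqref{split3}, the group $\Gamma/\mathcal{N}$ is generated by the images of $\mathcal{K}$ and $\Gamma'$, and these images commute. So $\mathcal{N}\mathcal{K}$ is normal in $\Gamma$ and $\Gamma=\mathcal{N}\mathcal{K}\,\Gamma'$.

Let $A\subset\Gamma$ be internal. By saturation, $A\subset A_1\mathcal{K}A_2$ for some internal $A_1\subset\mathcal{N}$ and $A_2\subset\Gamma'$. Cover $A_2$ by finitely many sets $fQ'$ with $f\in\Gamma'$. Each $f^{-1}A_1\mathcal{K}f$ is an internal subset of $\mathcal{N}\mathcal{K}$, so it is covered by finitely many left translates of $Q\mathcal{K}$. Since
$$
A\subset\bigcup_f f\,(f^{-1}A_1\mathcal{K}f)\,Q',
$$
the set $Q\mathcal{K}Q'$ is generic in $\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
(A) Suppose that there is no such constant. Take a pair $(G_j,S_j)$ that fails for $C=j$, and pass to the ultraproduct $(G,S)$. Then $S$ is the image of a path $\gamma$. Proposition~\ref{internal}(A) gives $S\subset I(X_1)\cdots I(X_m)\subset\Gamma$. By saturation this product lies in some $S^n$. By {\L}o\'s's theorem, almost all pairs $(G_j,S_j)$ satisfy (A) with $C=\max\{m,n\}$, a contradiction.

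(B) As in (A), it suffices to treat an internal pair. Let $G$ be solvable. Lifting $\gamma$, we can assume that $G$ is simply connected. Take segments as in Proposition~\ref{internal}(A). Among them choose $X_1,\dots,X_p$ whose images in the vector group $G/[G,G]$ form a maximal basis of the set of all the images. Then
$$
\gamma(t)=\exp(t_1(t)X_1)\cdots\exp(t_p(t)X_p)\,\nu(t),
$$
where the functions $t_i$ are continuous and bounded by a standard number, and $\nu$ is a path in $\Gamma\cap[G,G]$. The group $[G,G]$ is simply connected and nilpotent, and $\Delta=1$ on it. So $\log\nu$ is a path in $\fL\cap[\fg,\fg]$. Lemma~\ref{Llemma}(B) puts $\nu$ in a product $I(X_{p+1})\cdots I(X_m)$ of linearly independent segments from $[\fg,\fg]$. It remains to multiply $X_1,\dots,X_p$ by a standard number.

If $G$ is nilpotent, then $\Delta=1$ and we are in Case 1. We take for $E$ the unit ball of an $\varepsilon$-norm for $\sigma$ with $\varepsilon$ small.

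(C) For an internal pair, the hypothesis implies that the characters $\chi_j$ are finite on $\Gamma$. By Proposition~\ref{internal}(B) and saturation, some $S^m$ is generic. Arguing as in (A), we find $C_0=C_0(d)$ with the following property: for every ordinary pair $(G,S)$ satisfying the hypothesis, there are $m\le C_0$ and a set $F$ with $|F|\le C_0$ such that $S^{2m}\subset FS^m$. By induction, $S^{im}\subset F^{i-1}S^m$ for all $i\ge1$. So for $C\ge C_0$ we have $S^{2C}\subset F^{2C-1}S^C$.
\end{proof}

\subsection*{Length functions}

As in \cite{Ar22}, two non-negative functions are \emph{equivalent}, written $\ell\simeq\ell'$, if each is bounded by an affine function of the other. A length function is \emph{symmetric} if $\ell(g^{-1})=\ell(g)$ and $\ell(1)=0$. It is \emph{proper} if its balls $B(r):=\{g:\ell(g)\le r\}$ are relatively compact.

\begin{df}
A length function $\ell$ is \emph{connected} if there is $c>0$ such that every $g$ is joined to the identity by a path on which $\ell\le c\,\ell(g)+c$.
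\end{df}

This property depends only on the equivalence class of $\ell$. Word length functions are connected. So are the maximal exponentially distorted length functions of \cite{Ar22}, as their decomposition shows.

Let $\ell$ be proper, symmetric and connected, and let $U$ be a closed coordinate ball about the identity. Then for $r\ge1$ there is a symmetric Peano set $S_r$ such that
\begin{equation}\label{Sr}
B(r)\cup U\subset S_r\subset B(c'r),
\end{equation}
where $c'$ does not depend on $r$. Indeed, cover $B(r)$ by finitely many sets $gU$ with $g\in B(r)$, add $U$ and paths from $1$ to these points $g$, and symmetrize.

Suppose now that the Levi subgroups of $G$ have finite centre. This holds when $G$ is complex or linear. The Iwasawa decomposition of a Levi subgroup gives $G=KP$, where $K$ is a compact connected subgroup and $P$ is a connected solvable Lie subgroup.

\begin{thm}\label{lengths}
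Let $G=KP$ be as above, and let $\ell$ be a proper symmetric connected length function on $G$. Then there is $c>0$ such that for every $r\ge1$ there are linearly independent $X_1(r),\dots,X_m(r)$ in the Lie algebra of $P$ with
$$
B(r)\subset K\,I(X_1(r))\cdots I(X_m(r))\subset B(cr).
$$
In particular, $\ell(g)$ is equivalent to the infimum of those $r\ge1$ for which $g$ lies in the middle set.
\end{thm}
\begin{proof}
Let $\gamma$ be a path with image $S_r$. The multiplication map $K\times P\to G$ is a fibre bundle, so $\gamma(t)=k(t)p(t)$ for some paths $k$ in $K$ and $p$ in $P$. Since $\ell$ is bounded on $K$, we have $p\subset B(c''r)$ with $c''$ independent of $r$. Apply Theorem~\ref{main}(B) to the subset $p\cup p^{-1}$ of $P$.
\end{proof}

\begin{co}\label{nilp}
Let $G$ be a simply connected nilpotent Lie group. Up to equivalence, the proper symmetric connected length functions on $G$ are exactly the functions
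$$
\varphi(g)=\inf\{r\ge1:\ \log g\in E_r\},
$$
where $(E_r)_{r\ge1}$ is a family of ellipsoids in $\fg$, centred at $0$ and with non-empty interior, such that for some $c\ge1$
\begin{equation}\label{gauge}
[E_r,E_r]\subset E_r\qquad\text{and}\qquad tE_r\subset E_R\quad\text{whenever }t\ge1,\ R\ge ctr.
\end{equation}
\end{co}
\begin{proof}
Given $\ell$, Theorem~\ref{main}(B) and \eqref{Sr} yield ellipsoids with $[E_r,E_r]\subset E_r$ and $B(r)\subset\exp E_r\subset B(c_1r)$. If $Y\in E_r$ and $t\ge1$, then $\ell(\exp tY)\le\lceil t\rceil c_1r\le2c_1tr$. This gives \eqref{gauge}, and clearly $\ell\simeq\varphi$.

Conversely, assume \eqref{gauge}. Let $\ell(g)$ be the infimum of $\sum r_i$ over all factorizations $g=\prod\exp Y_i$ with $Y_i\in E_{r_i}$. This is a symmetric length function, and $\ell\le\varphi$.

Take such a factorization and put $R:=\sum r_i$. In the admissible norm with unit ball $E_{cR}$ we have $\|Y_i\|\le r_i/R$, so $\sum\|Y_i\|\le1$. The Campbell--Hausdorff formula gives $\|\log g\|\le c_2$, where $c_2\ge1$ depends only on the nilpotency class. By \eqref{gauge} we get $\varphi(g)\le c^2c_2R$. So $\ell\simeq\varphi$, and $\varphi$ is evidently proper and connected.
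\end{proof}

\begin{exm}
On the complex Heisenberg group take the ellipsoids with semi-axes $r$, $r$ and $e^{2r}$ in the standard coordinates $a,b,c$. We obtain $|a|+|b|+\log(1+|c|)$, the maximal length function exponentially distorted on the centre \cite{Ar22}. The semi-axes $r,r,r^2$ give a word length function. In general, \eqref{gauge} allows the directions of the axes to depend on $r$ as well.
\end{exm}

\subsection*{Volume doubling}

A connected Lie group has polynomial growth if and only if all eigenvalues of all the operators $\Ad g$ have absolute value $1$ \cite{Gu,Je}. Such a group is amenable. Compact groups and nilpotent groups are examples.

\begin{thm}\label{doubling}
For every $d$ there is $D_d$ with the following property. Let $G$ be a connected Lie group of polynomial growth and dimension at most $d$. Endow it with a left-invariant geodesic distance that induces its topology (for example, a Riemannian or sub-Riemannian one). Then for every $r>0$ the ball $B(2r)$ is covered by $D_d$ left translates of $B(r)$. In particular,
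$$
\vol B(2r)\le D_d\vol B(r).
$$
\end{thm}
\begin{proof}
Closed balls are compact and connected, and $B(r)B(r')=B(r+r')$. Put $\rho:=r/(2C)$. Cover $B(\rho)$ by finitely many closed coordinate balls that meet it and lie in $B(2\rho)$. Symmetrizing their union, we get a symmetric Peano set $S$ with $B(\rho)\subset S\subset B(2\rho)$. By Theorem~\ref{main}(C), we have $S^{2C}\subset FS^C$ with $|F|\le D$. Hence
$$
B(2r)=B(\rho)^{4C}\subset S^{4C}\subset F^3S^C\subset F^3B(r).\qedhere
$$
\end{proof}

For compact $G$ and Riemannian distances this is the conjecture of \cite{EGS}. By the results of that paper, it yields Poincar\'e inequalities and two-sided Gaussian heat kernel bounds that are uniform in the left-invariant metric.

\begin{co}\label{homog}
For every $n$ there is $D'_n$ with the following property. Let $M$ be a connected homogeneous Riemannian manifold of dimension $n$ with polynomial volume growth. Then $\vol B(x,2r)\le D'_n\vol B(x,r)$ for all $x\in M$ and $r>0$. If $M$ is compact, then the first positive eigenvalue of its Laplacian satisfies
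$$
\frac{\pi^2}{4}\le\lambda_1(M)\diam(M)^2\le16D_n'.
$$
\end{co}
\begin{proof}
The identity component $G$ of the isometry group acts transitively with compact stabilizers, and $\dim G\le n(n+1)/2$. For a suitable left-invariant metric on $G$, the orbit map is a Riemannian submersion. Its fibres are compact, so $G$ has polynomial growth. It maps balls onto balls of the same radius, so the first assertion follows from Theorem~\ref{doubling}.

The lower bound for $\lambda_1$ is due to Li \cite{Li}. The upper bound follows from doubling in the usual way. Take two points $x$ at distance $R:=\diam M$ from each other. The two functions $\max\{R/2-\operatorname{dist}(x,\cdot),0\}$ have disjoint supports up to a null set. Each has Rayleigh quotient at most
$$
\frac{\vol B(x,R/2)}{(R/4)^2\vol B(x,R/4)}\le\frac{16D_n'}{R^2}.\qedhere
$$
\end{proof}

We close with two comments on the hypotheses.

\begin{rem}
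Connectedness of $S$ is needed already on $\R$. If $S=\{0,\pm x_1,\dots,\pm x_m\}$ with the $x_i$ linearly independent over $\mathbb{Q}$, then for each $C$ the ratio $|S^{2C}|/|S^C|$ tends to infinity with $m$. Theorem~\ref{main}(C) also needs a bound on the eigenvalues, since it fails for large balls in a solvable group of exponential growth.
\end{rem}

\begin{rem}
For non-amenable groups we have obtained a decomposition only at large scales (Theorem~\ref{lengths}). Amenability enters the proof of Theorem~\ref{main} through \eqref{Delta}, which makes $\Delta$ unitary on commutators. We do not know whether Theorem~\ref{main}(A) holds for all connected Lie groups.
\end{rem}

\begin{thebibliography}{99}

\bibitem{Ar19} O.~Yu.~Aristov, \emph{Holomorphic functions of exponential type on connected complex Lie groups}, J. Lie Theory 29 (2019), 1045--1070.

\bibitem{Ar22} O.~Yu.~Aristov, \emph{Length functions exponentially distorted on subgroups of complex Lie groups}, arXiv:2208.12667.

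\bibitem{BGT} E.~Breuillard, B.~Green, T.~Tao, \emph{The structure of approximate groups}, Publ. Math. IH\'ES 116 (2012), 115--221.

\bibitem{Co} Y.~de~Cornulier, \emph{On lengths on semisimple groups}, J. Topol. Anal. 1 (2009), 113--121.

\bibitem{CSS} M.~Crainic, F.~Sch\"atz, I.~Struchiner, \emph{A survey on stability and rigidity results for Lie algebras}, Indag. Math. 25 (2014), 957--976.

\bibitem{EGS} N.~Eldredge, M.~Gordina, L.~Saloff-Coste, \emph{Left-invariant geometries on $\mathrm{SU}(2)$ are uniformly doubling}, Geom. Funct. Anal. 28 (2018), 1321--1367.

\bibitem{EGS2} N.~Eldredge, M.~Gordina, L.~Saloff-Coste, \emph{Uniform doubling for abelian products with $\mathrm{SU}(2)$}, preprint, 2024.

\bibitem{Gol} R.~Goldblatt, \emph{Lectures on the hyperreals}, Springer, 1998.

\bibitem{Go} M.~Goto, \emph{On an arcwise connected subgroup of a Lie group}, Proc. Amer. Math. Soc. 20 (1969), 157--162.

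\bibitem{Gu} Y.~Guivarc'h, \emph{Croissance polynomiale et p\'eriodes des fonctions harmoniques}, Bull. Soc. Math. France 101 (1973), 333--379.

\bibitem{Je} J.~W.~Jenkins, \emph{Growth of connected locally compact groups}, J. Funct. Anal. 12 (1973), 113--127.

\bibitem{JL} C.~Judge, R.~Lyons, \emph{Upper bounds for the spectral function on homogeneous spaces via volume growth}, Rev. Mat. Iberoam. 35 (2019), 1835--1858.

\bibitem{La} E.~A.~Lauret, \emph{Diameter and Laplace eigenvalue estimates for left-invariant metrics on compact Lie groups}, Potential Anal. 58 (2023), 37--70.

\bibitem{Li} P.~Li, \emph{Eigenvalue estimates on homogeneous manifolds}, Comment. Math. Helv. 55 (1980), 347--363.

\bibitem{NSW} A.~Nagel, E.~M.~Stein, S.~Wainger, \emph{Balls and metrics defined by vector fields I: Basic properties}, Acta Math. 155 (1985), 103--147.

\bibitem{PR} S.~Page, R.~W.~Richardson, \emph{Stable subalgebras of Lie algebras and associative algebras}, Trans. Amer. Math. Soc. 127 (1967), 302--312.

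\bibitem{Tao} T.~Tao, \emph{Inverse theorems for sets and measures of polynomial growth}, Q. J. Math. 68 (2017), 13--57.

\bibitem{Ya} H.~Yamabe, \emph{On an arcwise connected subgroup of a Lie group}, Osaka Math. J. 2 (1950), 13--14.

\end{thebibliography}

\end{document}
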